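\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newenvironment{proof}{\addvspace{\medskipamount}\par\noindent{\it Proof}.}
{\unskip\nobreak\hfill$\Box$\par\addvspace{\medskipamount}}

\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Ho}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\lip}{\mathrm{lip}}

\title{Tangent cones, rectifiability and spectral convergence for sub-Riemannian limits of totally geodesic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

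\begin{document}
\maketitle

\begin{abstract}
We describe the measured Gromov-Hausdorff limits, for the sub-Riemannian distance, of totally geodesic Riemannian foliations satisfying the curvature bounds which yield the generalized curvature dimension inequality. Collapsing is allowed. At almost every point of a limit, the tangent cone is unique and is a sub-Riemannian Carnot group of step at most two, whose topological dimension does not depend on the point. The limit is rectifiable, with $C^1$ sub-Riemannian manifolds as models. Its Cheeger energy is quadratic and, in the compact case, the spectra of the horizontal Laplacians converge. This is a sub-Riemannian counterpart of the structure theory of Cheeger and Colding.
\end{abstract}

\textbf{Keywords:} Sub-Riemannian geometry, Riemannian foliation, Ricci limit space, Carnot group, rectifiability

\medskip

\textbf{MSC2020: 53C17, 53C23, 53C12, 58J50}

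\tableofcontents

\section{Introduction}

In Riemannian geometry, a lower bound on the Ricci curvature has two kinds of consequences. It gives estimates which are uniform over all the manifolds satisfying the bound, and therefore precompact families. It also determines the infinitesimal structure of the limits of these families. By the work of Cheeger and Colding \cite{CC1,CC3}, completed by Colding and Naber \cite{CN}, a limit is rectifiable and has almost everywhere the same Euclidean tangent cone, and it carries a linear Laplacian which is the limit of the Laplacians. In sub-Riemannian geometry, the first part of this program rests on the generalized curvature dimension inequality of Baudoin and Garofalo \cite{BG}. Baudoin, Kim and Wang \cite{BKW} proved this inequality on Riemannian foliations with totally geodesic leaves, and Baudoin, Bonnefont, Garofalo and Munive \cite{BBGM} showed that it implies Gromov precompactness. This leaves the question of what the limits are, and in particular whether they are still sub-Riemannian.

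\medskip

This paper answers the question under exactly the hypotheses of \cite{BKW}: completeness, the Yang-Mills condition, a lower bound on the horizontal Ricci curvature, an upper bound on the torsion and uniform bracket generation. We assume no lower bound on volumes and no bound on the curvature of the leaves. Sasakian manifolds with Tanaka-Webster Ricci curvature bounded from below are a special case, and the results appear to be new for them as well. For every limit space $(X,d,\mu)$ we prove the following.
\begin{itemize}
\item At $\mu$-almost every point the measured tangent cone is unique. It is a sub-Riemannian Carnot group of step at most two with its Haar measure, and its topological dimension is independent of the point (Theorem \ref{tangent}).
\item Up to a null set, $X$ is a countable union of bi-Lipschitz copies of subsets of $C^1$ sub-Riemannian manifolds. On each of them $\mu$ is equivalent to a Hausdorff measure of integer dimension (Theorem \ref{rect}).
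\item The Cheeger energy of $X$ is a quadratic form and is the limit of the horizontal energies. If $X$ is compact, the eigenvalues converge (Theorem \ref{spectral}).
\item Without collapsing, $X$ is locally Ahlfors regular of the expected dimension, and is a topological manifold outside a closed set of codimension at least two (Theorem \ref{noncollapsed}).
\end{itemize}

Let us compare these statements with earlier work. Mitchell \cite{Mi} identified the tangent cones of a smooth equiregular sub-Riemannian manifold, and limits of converging families of vector fields on a fixed manifold are studied in \cite{ALN}. In our sequences the manifold and its topology vary, and the dimension may drop. Le Donne \cite{LD} proved that if a doubling geodesic space has unique tangents almost everywhere, then almost all of them are sub-Finsler Carnot groups; there uniqueness is the hypothesis. The structure theory of $\mathrm{RCD}$ spaces \cite{MN,BPS} does not apply to $X$, because sub-Riemannian manifolds violate the classical curvature dimension condition \cite{RS}. Even the measure contraction property can fail in step two \cite{RZ}. The synthetic framework of \cite{BMR} provides compactness theorems, but no description of the tangent cones of the limits. Finally, a Poincar\'e inequality does not by itself force the dimension to be an integer, even among non-smooth sub-Riemannian manifolds \cite{EL}.

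\medskip

We use the Riemannian theory as a tool, through the canonical variation $g_\ve$ of the metric. When the leaves have nonnegative Ricci curvature, the Ricci curvature of $g_\ve$ is at least of order $-1/\ve$, a fact already exploited in \cite{BB,BGKT}. Thus $X$ carries a family of Ricci limit distances $d_\ve$. The sub-Riemannian geometry at scale $r$ is seen by $d_{r^2}$, whose curvature bound does not improve under rescaling by $r$, so the regularity theorem for a fixed $\ve$ does not identify the tangent cones. We identify them by showing that the horizontal carr\'e du champ survives in the limit and has Sobolev coefficients in suitable charts. The coordinates in its kernel can then be blown up at second order, and the derivatives of the coefficients become the structure constants of a Carnot group. The use of charts with $L^2$ Hessian bounds comes from \cite{CC3} (see also \cite{BPS}), and the first order expansion of Sobolev functions follows \cite{Cheeger}.

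\medskip

Section 2 fixes the setting, establishes uniform estimates for the canonical variation and lists the Riemannian results that we quote. Section 3 builds the horizontal calculus on a limit space. Tangent cones are determined in Section 4 and rectifiability is proved in Section 5. Section 6 treats the convergence of the horizontal Laplacians and the non-collapsed case.

\section{Preliminaries}

Let $\M$ be a connected manifold of dimension $n+m$, with a foliation by $m$-dimensional leaves and a complete bundle-like metric $g$ for which the leaves are totally geodesic. We write $\V$ for the tangent bundle of the leaves, $\Ho$ for its orthogonal complement, and $\pi_\V,\pi_\Ho$ for the projections. Let $\nabla$ be the Bott connection and $\mathfrak{Ric}_\Ho$ its horizontal Ricci curvature. Its torsion is given on horizontal fields by $T(X,Y)=-\pi_\V[X,Y]$.

Fix $K\ge0$ and $\kappa,\rho_2>0$. We denote by $\mathcal C$ the class of those $\M$ which are Yang-Mills, that is $\sum_i(\nabla_{X_i}T)(X_i,\cdot)=0$, and satisfy
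\begin{equation}\label{hyp}
\mathfrak{Ric}_\Ho\ge-K,\quad \sum_{i}|T(X,X_i)|^2\le\kappa|X|^2,\quad \frac14\sum_{i,j}\langle T(X_i,X_j),Z\rangle^2\ge\rho_2|Z|^2 .
\end{equation}
Here $X\in\Ho$, $Z\in\V$, and $X_1,\dots,X_n$ is an orthonormal horizontal frame. These are the hypotheses of \cite[Section 5]{BKW}. Until Section 4, the constants $C$ depend only on $n,m,K,\kappa,\rho_2$.

Let $d$ be the sub-Riemannian distance of $(\Ho,g_\Ho)$, with balls $B(x,r)$, and let $\vol$ be the volume of $g$. Put $\Gamma(f)=|\nabla_\Ho f|^2$ and $\Gamma^\V(f)=|\nabla_\V f|^2$. The horizontal Laplacian $L$ and the vertical Laplacian $\Delta_\V$ are the traces on $\Ho$ and $\V$ of the Riemannian Hessian. The canonical variation $g_\ve=g_\Ho\oplus\ve^{-1}g_\V$ has volume $\ve^{-m/2}\vol$, and its carr\'e du champ and Laplacian are
\[
\Gamma^\ve=\Gamma+\ve\Gamma^\V,\qquad \Delta_\ve=L+\ve\Delta_\V .
\]
Its distance and balls are denoted by $d_\ve$ and $B_\ve(x,r)$.

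By \cite[Theorem 5.1]{BKW}, for all $\ve>0$,
\begin{equation}\label{CD}
\Gamma_2(f)+\ve\Gamma_2^\V(f)\ge\frac1n(Lf)^2-\Big(K+\frac\kappa\ve\Big)\Gamma(f)+\rho_2\Gamma^\V(f),
\end{equation}
where $\Gamma_2(f)=\frac12L\Gamma(f)-\Gamma(f,Lf)$ and $\Gamma_2^\V(f)=\frac12L\Gamma^\V(f)-\Gamma^\V(f,Lf)$. It is also shown in \cite{BKW} that the semigroups of $L$ and $\Delta_1$ commute, and that the volume and distance comparison theorems of \cite{BBGM} apply. These theorems state that
\begin{equation}\label{BBGM}
\vol(B(x,2r))\le Ce^{Cr^2}\vol(B(x,r)),\qquad d\le C\big(d_1+\sqrt{d_1}\big).
\end{equation}

The foliation need not survive in a limit, as the following example shows.

\begin{example}\label{grushin}
Give $\R^3$ the orthonormal frame $\partial_x$, $\partial_y+x\partial_z$, $\partial_z$, the leaves being the $z$-lines. The quotients by the translations $y\mapsto y+1/j$ all belong to one class $\mathcal C$. They converge to the Grushin plane, which is defined by the fields $\partial_x$ and $x\partial_z$. Where $x\ne0$, the vertical direction has become horizontal and the tangent cone is $\R^2$. On the line $x=0$ the tangent cone is the Grushin plane itself, which is not a group.
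\end{example}

We shall use the following theorem of Blumenthal and Hebda \cite{BH}. A horizontal path and a leafwise path with the same origin are two sides of a unique \emph{rectangle}, that is, a map on $[0,1]^2$ which is horizontal in the first variable and leafwise in the second. In our setting opposite sides have the same length. In particular, a horizontal path induces an isometry between the universal covers of the leaves through its endpoints.

\begin{lemma}\label{normal}
Let $\M\in\mathcal C$. There is a metric $g'_\V$ on $\V$, with $g_\V\le g_\V'\le Cg_\V$, whose leaves have nonnegative sectional curvature and such that $g_\Ho\oplus g'_\V$ satisfies all the above hypotheses with $C\kappa$ in place of $\kappa$. Its volume is a constant multiple of $\vol$.
\end{lemma}

\begin{proof}
Let $F$ be the universal cover of a leaf and $\mathfrak b$ the space of bounded Killing fields of $F$. The isometry group of $F$ preserves $\mathfrak b$ and its supremum norm, so $\mathfrak b$ is a Lie algebra. Since $\dim\mathfrak b\le m^2$, John's ellipsoid gives an invariant Euclidean norm with $\|\xi\|_\infty\le|\xi|_{\mathfrak b}\le m\|\xi\|_\infty$.

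The Bott connection on $\Ho$ is flat along the leaves, so an orthonormal horizontal frame at one point extends to a parallel orthonormal frame along $F$. Locally these fields are restrictions of basic fields. The flows of basic fields preserve $g_\V$, and $T_{ij}=T(X_i,X_j)$ is the difference of a basic field and the bracket of two basic fields. Hence $T_{ij}$ is a Killing field of $F$, and $\sum|T_{ij}|^2\le n\kappa$ everywhere. By \eqref{hyp}, every $v\in T_yF$ can be written $\sum c_{ij}T_{ij}(y)$ with $|c|\le|v|/(2\sqrt{\rho_2})$. Therefore
\[
|v|'=\min\{|\xi|_{\mathfrak b}:\ \xi\in\mathfrak b,\ \xi(y)=v\}
\]
satisfies $|v|\le|v|'\le m\sqrt{n\kappa/(4\rho_2)}\,|v|$. This metric is the quotient of a bi-invariant metric on a group acting transitively on $F$, so it has nonnegative curvature.

The construction commutes with isometries between universal covers of leaves. It thus defines a metric $g'_\V$ on $\V$ which is invariant under horizontal transport. It follows that $g'_\V$ is smooth and that the leaves remain totally geodesic. The ratio of the volume forms is constant along leaves, by homogeneity, and along horizontal paths, so it is constant. Finally $T$, $\mathfrak{Ric}_\Ho$ and the Yang-Mills condition do not involve the vertical metric, and the last two bounds in \eqref{hyp} persist because the two metrics are comparable.
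\end{proof}

This change affects neither $d$ nor $L$, and multiplies the volume by a controlled constant. From now on we assume that it has been made, and we rename the constants.

\begin{lemma}\label{estimates}
Let $\ve>0$ and let $\nabla^R$ be the Levi-Civita connection of $g$. Then
\begin{equation}\label{ricci}
\mathrm{Ric}(g_\ve)\ge-\Big(K+\frac{\kappa}{2\ve}\Big)g_\ve,\qquad |\nabla^R\pi_\Ho|\le C .
\end{equation}
A path $\gamma$ has the same endpoints as a horizontal path of length $\int|\pi_\Ho\dot\gamma|$ followed by a leafwise path of length $\int|\pi_\V\dot\gamma|$. Moreover
\begin{equation}\label{dist}
d_\ve\le d\le d_\ve+C\big(\ve^{1/2}d_\ve+\ve^{1/4}d_\ve^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
We use O'Neill's formulas \cite[Chapter 9]{Besse}. For $X$ horizontal, $\mathrm{Ric}(g_\ve)(X,X)=\mathfrak{Ric}_\Ho(X,X)-\frac1{2\ve}\sum_i|T(X,X_i)|^2$. The mixed terms vanish by the Yang-Mills condition, and the vertical part is at least the Ricci curvature of the leaves. Since the leaves are totally geodesic, $\nabla^R\pi_\Ho$ is determined by O'Neill's tensor $-\frac12T$. This gives \eqref{ricci}.

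A short piece of $\gamma$ lies in an open set where the foliation is a Riemannian submersion. Transporting $\gamma(t)$ horizontally back along the projection of this piece, we get a leafwise path with speed $|\pi_\V\dot\gamma|$. So the piece can be replaced by a leafwise path and a horizontal path of the stated lengths. Rectangles allow us to reorder all these paths. If $\gamma$ has $g_\ve$-length $\ell$, the two resulting lengths are at most $\ell$ and $\ve^{1/2}\ell$. We obtain \eqref{dist} by applying \eqref{BBGM} to the endpoints of the leafwise path.
\end{proof}

We now list the Riemannian results that we need. A \emph{Ricci limit} is a pointed measured Gromov-Hausdorff limit of complete Riemannian manifolds of dimension $n+m$, with normalized volumes and a common lower Ricci bound. Limits of Ricci limits with a common bound are Ricci limits.

Convergence of spaces $(Y_i,\mu_i)\to(Y,\mu)$ is realized by Borel approximating maps $\psi_i:Y_i\to Y$, and strong and weak $L^p$ convergence are defined by means of these maps \cite{GMS,AH1}. We say that $w_i\to w$ \emph{in measure} if
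\[
\int\phi(\psi_i,w_i)\,d\mu_i\longrightarrow\int\phi(\cdot,w)\,d\mu
\]
for all bounded continuous $\phi$ whose support is bounded in the first variable. Strong $L^1_{loc}$ or $L^2_{loc}$ convergence implies convergence in measure. The latter is preserved by continuous operations on finitely many functions, and by modifications on sets whose measure tends to zero on each ball.

In the next five statements, all spaces are Ricci limits with a common lower bound, and $|\nabla w|^2$ and $\Delta$ denote their carr\'e du champ and Laplacian.
\begin{itemize}
\item[(R1)] The Bishop-Gromov and Poincar\'e inequalities hold on balls. For a Lipschitz function, $|\nabla w|$ is almost everywhere the slope $\lip\,w$. A Sobolev function with locally bounded gradient is locally Lipschitz, with the corresponding bound \cite{CC3,Cheeger}.
\item[(R2)] There is an integer $N\le n+m$, the \emph{essential dimension}, such that almost all of the space is covered by countably many compact sets with bi-Lipschitz maps into $\R^N$ sending the measure to an absolutely continuous one. The cotangent bundle has rank $N$ almost everywhere \cite{CC3,CN}. The essential dimension is lower semicontinuous under convergence \cite{Kit}.
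\item[(R3)] If $w_i$ is bounded in $W^{1,2}$ on each ball, a subsequence converges strongly in $L^2_{loc}$ to some $w\in W^{1,2}_{loc}$, and every weak limit of the measures $|\nabla w_i|^2\mu_i$ dominates $|\nabla w|^2\mu$. If $\Delta w_i$ is also bounded in $L^2$ on each ball, then $\Delta w_i\to\Delta w$ weakly. For two such sequences, $\langle\nabla w_i,\nabla w_i'\rangle\to\langle\nabla w,\nabla w'\rangle$ strongly in $L^1_{loc}$ \cite{AH1,AH2}.
\item[(R4)] The energies are lower semicontinuous along weakly $L^2$-convergent sequences. The heat semigroups preserve strong, hence also weak, $L^2$ convergence \cite{GMS}.
\item[(R5)] Suppose that the lower Ricci bounds tend to $0$ and that the limit has essential dimension at most $N$. If $v^1,\dots,v^N$ are harmonic functions on it with orthonormal gradients, then $v$ is an isometry onto $\R^N$. Indeed $v$ splits off a factor $\R^N$ (see \cite[Lemma 1.21]{ABS}), and the other factor has essential dimension $0$.
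\end{itemize}

\section{Horizontal calculus on limit spaces}

A \emph{limit space} is a pointed measured Gromov-Hausdorff limit
\[
(\M_j,d,\mu_j,o_j)\longrightarrow(X,d,\mu,o),\qquad \M_j\in\mathcal C,\quad \mu_j=\frac{\vol}{\vol(B(o_j,1))}.
\]
By \eqref{BBGM}, every sequence in $\mathcal C$ has a convergent subsequence, and $(X,d,\mu)$ is locally doubling. The class $\mathcal C$ is invariant under $g\mapsto r^{-2}g_\Ho\oplus r^{-4}g_\V$ for $r\le1$, and for all $r$ if $K=0$. So when $K=0$, asymptotic cones are limit spaces.

We fix a limit space and its approximating sequence. The functions $d_\ve$ on $\M_j\times\M_j$ are $1$-Lipschitz for $d$ in each variable, and $d_{\ve'}\le d_\ve\le(\ve'/\ve)^{1/2}d_{\ve'}$ for $\ve\le\ve'$. After extracting a subsequence, they converge for all $\ve$, uniformly on bounded sets, to functions $d_\ve$ on $X\times X$ satisfying \eqref{dist}. These are mutually bi-Lipschitz distances with the same topology and the same bounded sets as $d$. Each $(X,d_\ve,\mu)$ is a Ricci limit with the lower bound \eqref{ricci}, and the same approximating maps serve for all $\ve$.

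We write $\Gamma^\ve$ and $\Delta_\ve$ for the carr\'e du champ and the Laplacian of $(X,d_\ve,\mu)$. Its Sobolev space $W^{1,2}$ and its essential dimension $N$ do not depend on $\ve$. Let $\A$ be the linear span of the functions $e^{t\Delta_1}\phi$, where $t>0$ and $\phi$ is $d_1$-Lipschitz with compact support. It is dense in $W^{1,2}$.

\begin{proposition}\label{calculus}
\begin{enumerate}
\item There are nonnegative symmetric bilinear maps $\Gamma,\Gamma^\V$ from $W^{1,2}\times W^{1,2}$ to $L^1$ such that $\Gamma^\ve=\Gamma+\ve\Gamma^\V$ for all $\ve>0$. Almost everywhere, their Gram matrices have rank at most $n$ and $m$ respectively.
\item Each $f\in\A$ is $d_1$-Lipschitz, and there are $Lf,\Delta_\V f\in L^2$ such that $\Delta_\ve f=Lf+\ve\Delta_\V f$ for all $\ve>0$.
\item If $f,h\in\A$, then $\Gamma(f,h)\in W^{1,2}$.
\item If $f\in\A^N$, there is $\Theta\in L^1$ such that, for every $\lambda\in\R^N$, the function $w=\Gamma(\lambda\cdot f)^{1/2}$ belongs to $W^{1,2}$ and $\Gamma^1(w)\le|\lambda|^2\Theta$.
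\end{enumerate}
\end{proposition}

\begin{proof}
Let $f=e^{t\Delta_1}\phi$. Choose uniformly $d_1$-Lipschitz functions $\phi_j$ on $\M_j$, with uniformly bounded supports, which converge uniformly to $\phi$, and put $f_j=e^{t\Delta_1}\phi_j$. Taking linear combinations, we associate such a sequence with each $f\in\A$. By (R4), $f_j\to f$ strongly in $L^2$. The Bakry-\'Emery estimate and the integrated Bochner formula for $g_1$ give
\begin{equation}\label{hess}
\sup_j\big(\|df_j\|_\infty+\|df_j\|_2+\|\Hess f_j\|_2\big)<\infty .
\end{equation}
Thus $Lf_j$ and $\Delta_\V f_j$ are bounded in $L^2$, and the second part of (R3) applies to $f_j$ \emph{for every $\ve$ at once}. For $f,h\in\A$ we get $\Delta_\ve f_j\to\Delta_\ve f$ weakly and $\Gamma^\ve(f_j,h_j)\to\Gamma^\ve(f,h)$ in measure. The approximating quantities are affine in $\ve$, so their limits are affine too. This proves the second assertion and defines $\Gamma,\Gamma^\V$ on $\A$. They are nonnegative because $\Gamma^\ve\ge0$ for all $\ve$, and they extend to $W^{1,2}$ by density. The rank conditions are closed and hold on $\M_j$, so they pass to the limit.

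By \eqref{ricci}, on $\M_j$ we have
\[
|\nabla^R(\nabla_\Ho f_j)|\le|\Hess f_j|+C|df_j| .
\]
With \eqref{hess}, this shows that $\Gamma(f_j,h_j)$ is bounded in $W^{1,2}$, and (R3) gives the third assertion. For the last one, $w_j=\Gamma(\lambda\cdot f_j)^{1/2}$ converges to $w$ in measure and satisfies $|dw_j|\le|\lambda|(|\Hess f_j|+C|df_j|)$. Let $\sigma$ be a weak limit of the measures $(|\Hess f_j|+C|df_j|)^2\mu_j$ along a subsequence. It is finite, and $\Gamma^1(w)\mu\le|\lambda|^2\sigma$ by (R3). We take for $\Theta$ the density of the absolutely continuous part of $\sigma$.
\end{proof}

We write $[w]_{x,r}$ for the mean of $w$ on the sub-Riemannian ball $B(x,r)$.

\begin{lemma}\label{telescope}
Let $w\in W^{1,2}_{loc}$, $x\in X$ and $s_0\le1$. Suppose that $[\Gamma^{s^2}(w)]_{x,s}\le a(s)^2$ for $0<s\le s_0$, where $a$ is nondecreasing. Then $[w]_{x,s}$ has a limit $w(x)$ as $s\to0$, and
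\[
\big[\,|w-w(x)|^2\big]_{x,s}\le Cs^2a(Cs)^2,\qquad 0<s\le s_0/C .
\]
\end{lemma}

\begin{proof}
By \eqref{dist}, $B(x,s)\subset B_{s^2}(x,s)\subset B(x,Cs)$. The Ricci lower bound of $d_{s^2}$ is $-Cs^{-2}$, so its Poincar\'e inequality at radius $s$ holds with a uniform constant. Together with doubling, this gives
\[
\big[\,|w-[w]_{x,s}|^2\big]_{x,s}\le Cs^2[\Gamma^{s^2}(w)]_{x,Cs}\le Cs^2a(Cs)^2 .
\]
In particular $|[w]_{x,s}-[w]_{x,s/2}|\le Cs\,a(Cs)$, and we sum over dyadic radii.
\end{proof}

\section{Tangent cones}

A sub-Riemannian Carnot group is a stratified nilpotent Lie group with the Carnot-Carath\'eodory distance $d_{CC}$ of a Euclidean norm on its first layer. Euclidean spaces, including the point, are those of step at most one. Our main result is the following.

\begin{theorem}\label{tangent}
Let $(X,d,\mu)$ be a limit space. There is an integer $N\le n+m$ with the following property. For $\mu$-almost every $x$ there is a sub-Riemannian Carnot group $\G_x$ of step at most two and of dimension $N$ such that, as $r\to0$,
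\[
\Big(X,\frac dr,\frac{\mu}{\mu(B(x,r))},x\Big)\longrightarrow(\G_x,d_{CC},\mathrm{Haar},e)
\]
in the pointed measured Gromov-Hausdorff sense. The layers of $\G_x$ have dimensions $k(x)\le n$ and $N-k(x)\le m$.
\end{theorem}

Every step two Carnot group occurs, since it belongs to some class $\mathcal C$. Example \ref{grushin} shows that an exceptional set is unavoidable. The proof occupies the rest of the section. The integer $N$ is the essential dimension of Section 3; if $N=0$ then $X$ is a point, so we assume $N\ge1$. We begin with a criterion for a Ricci limit to be a given smooth manifold.

\begin{lemma}\label{recognition}
Let $Y$ be a Ricci limit of essential dimension at most $N$, and let $\mathbf g$ be a complete Riemannian metric on $\R^N$. Let $\Phi:Y\to\R^N$ be a locally Lipschitz map whose components have locally bounded Laplacians and satisfy $\langle\nabla\Phi^a,\nabla\Phi^b\rangle=\mathbf g^{ab}\circ\Phi$. Then $\Phi$ is an isometry onto $(\R^N,\mathbf g)$.
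\end{lemma}

\begin{proof}
Let $y_i\to y$ and $s_i\to0$, and use linear coordinates which are orthonormal at $\Phi(y)$. A subsequence of the spaces $(Y,d_Y/s_i,y_i)$, with normalized measures, converges to a Ricci limit of essential dimension at most $N$, by (R2). The maps $(\Phi-\Phi(y_i))/s_i$ are uniformly Lipschitz on balls and their Laplacians tend to zero. By (R3), a subsequence converges locally uniformly to a harmonic map $v$ whose components have orthonormal gradients. By (R5), $v$ is an isometry onto $\R^N$.

Taking $s_i=d_Y(y_i,y_i')$, we deduce that
\[
d_{\mathbf g}(\Phi(y_i),\Phi(y_i'))/d_Y(y_i,y_i')\to1
\]
whenever distinct points $y_i,y_i'$ converge to $y$. So $\Phi$ is locally bi-Lipschitz and preserves the length of curves.

To see that $\Phi$ is open, take a small closed ball around $y$ on which it is $2$-bi-Lipschitz. If $p$ is close enough to $\Phi(y)$, the function $d_{\mathbf g}(p,\Phi(\cdot))$ attains its minimum over this ball at an interior point $y'$. The blow-ups $v$ at $y'$ are onto. Hence, if $\Phi(y')\ne p$, there are points near $y'$ whose images move away from $\Phi(y')$ asymptotically in the direction of a minimizing geodesic to $p$. This contradicts minimality, so $\Phi(y')=p$.

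Thus $\Phi$ is a length preserving local homeomorphism from a complete length space to a Riemannian manifold. It is a covering map \cite[Proposition I.3.28]{BrH}, and therefore an isometry because $\R^N$ is simply connected.
\end{proof}

We now choose coordinates. Let $\A_0\subset\A$ be countable and dense in $W^{1,2}$. For $f=(f^1,\dots,f^N)\in\A_0^N$, consider the bounded Gram matrices
\[
G=\big(\Gamma(f^a,f^b)\big),\qquad V=\big(\Gamma^\V(f^a,f^b)\big).
\]
The entries of $G$ belong to $W^{1,2}$. Fix Borel representatives of all functions. We call $x$ \emph{regular for $f$} if the following hold, Lebesgue points being taken with respect to the balls of $d$.
\begin{itemize}
\item The matrix $G(x)+V(x)$ is invertible, and $x$ is a density point of the set where $G$ has the same rank as $G(x)$.
\item The point $x$ is an $L^2$ Lebesgue point of $Lf$ and $\Delta_\V f$. It is a Lebesgue point of $\Theta$, and of $\Gamma(h,h')$ and $\Gamma^\V(h,h')$ for $h,h'$ among the $f^a$ and the $G^{ab}$.
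\item At $x$, the Gram matrix of $f^1,\dots,f^N,G^{ab}$ for $\Gamma^1$ is singular for all $a,b$, and the rank bounds of Proposition \ref{calculus} hold for $G$ and $V$.
\end{itemize}
The cotangent bundle has rank $N$ and is generated by the differentials of the functions of $\A_0$. Since $\mu$ is locally doubling for $d$, almost every point is regular for some $f$.

Fix such $f$ and $x$. From now on, constants may depend on $f$ and $x$, but not on radii. Let $k$ be the rank of $G(x)$ and $l=N-k$. The form $V(x)$ is positive definite on the kernel of $G(x)$, so $k\le n$ and $l\le m$. An invertible linear transformation of $f-f(x)$ gives functions $u^1,\dots,u^k,z^1,\dots,z^l$ which vanish at $x$ and satisfy, at $x$,
\begin{equation}\label{normalform}
\Gamma(u^a,u^b)=\delta_{ab},\qquad \Gamma(u^a,z^\alpha)=\Gamma(z^\alpha,z^\beta)=0,\qquad \Gamma^\V(z^\alpha,z^\beta)=\delta_{\alpha\beta}.
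\end{equation}

\begin{lemma}\label{taylor}
There are $k\times k$ matrices $A^1,\dots,A^l$ such that, as $r\to0$,
\[
[\Gamma(z^\alpha)]_{x,r}=O(r^2),\qquad [\,|z|^2]_{x,r}=O(r^4),\qquad \big[\,|\Gamma(u^a,z^\alpha)-(A^\alpha u)_a|^2\big]_{x,r}=o(r^2).
\]
\end{lemma}

\begin{proof}
Let $w=\Gamma(z^\alpha)^{1/2}$. By Proposition \ref{calculus}, $[\Gamma^{s^2}(w)]_{x,s}\le C[\Theta]_{x,s}\le C$, and $[w]_{x,s}\to0$ by \eqref{normalform}. Lemma \ref{telescope} gives the first estimate. Since $\Gamma^\V(z^\alpha)$ is bounded, it follows that $[\Gamma^{s^2}(z^\alpha)]_{x,s}\le Cs^2$. The same lemma, applied to $z^\alpha$, gives the second estimate.

For each entry $G^{ab}$, regularity provides $c\in\R^N$ such that $\Gamma^1(G^{ab}-c\cdot f)$ has Lebesgue value $0$ at $x$. The function $h=\Gamma(u^a,z^\alpha)$ is a linear combination of the entries of $G$, and its Lebesgue value is $0$. Hence there are constant vectors $c',c''$ such that $[\Gamma^1(h-c'\cdot u-c''\cdot z)]_{x,s}\to0$. By Lemma \ref{telescope},
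\[
\big[\,|h-c'\cdot u-c''\cdot z|^2\big]_{x,r}=o(r^2).
\]
The term $c''\cdot z$ is negligible by the second estimate. We take $c'$ as the $a$-th row of $A^\alpha$.
\end{proof}

Let $\G_x$ be $\R^k\times\R^l$ with the group law
\[
(u,z)\cdot(u',z')=\big(u+u',\ z+z'+(\langle A^\alpha u,u'\rangle)_\alpha\big).
\]
Lebesgue measure is a Haar measure, and a basis of left invariant fields is
\[
X_a=\partial_{u^a}+\sum_\alpha(A^\alpha u)_a\partial_{z^\alpha},\qquad Z_\alpha=\partial_{z^\alpha}.
\]
The $Z_\alpha$ are central and $[X_a,X_b]=\sum_\alpha(A^\alpha_{ba}-A^\alpha_{ab})Z_\alpha$. Let $\mathbf g_\ve$ be the left invariant metric for which the fields $X_a,\sqrt\ve Z_\alpha$ are orthonormal. We blow up the coordinates anisotropically by setting
\[
\Phi_r=(u_r,z_r)=(u/r,\ z/r^2).
\]

\begin{proposition}\label{blowup}
The fields $X_a$ generate the Lie algebra of $\G_x$. Every sequence $r_i\to0$ has a subsequence along which the rescaled spaces of Theorem \ref{tangent} converge to a space $(Y,d^Y,\mu^Y,y_0)$, and $\Phi_{r_i}$ converges strongly in $L^2_{loc}$ to an isometry $\Phi:(Y,d^Y)\to(\G_x,d_{CC})$. It satisfies $\Phi(y_0)=0$, and $\Phi_*\mu^Y$ is a Haar measure.
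\end{proposition}

\begin{proof}
For $r\le1$, the distances $d/r$ and $d_{\ve r^2}/r$ satisfy \eqref{dist}, and the second one has the Ricci lower bound in \eqref{ricci}, both uniformly in $r$. As in Section 3, we extract a subsequence along which they converge, for all $\ve$, to distances $d^Y$ and $d_\ve^Y$ on a space $Y$. By \eqref{dist}, $d^Y=\lim_{\ve\to0}d^Y_\ve$. Each $(Y,d_\ve^Y,\mu^Y)$ is a Ricci limit, and its essential dimension is at most $N$ by (R2).

The carr\'e du champ and the Laplacian of $d_{\ve r^2}/r$ are
\[
\Gamma_{(r)}=r^2\Gamma+\ve r^4\Gamma^\V,\qquad \Delta_{(r)}=r^2L+\ve r^4\Delta_\V .
\]
We therefore have
\begin{align*}
\Gamma_{(r)}(u_r^a,u_r^b)&=\Gamma(u^a,u^b)+O(r^2), & \Delta_{(r)}u_r&=rLu+\ve r^3\Delta_\V u,\\
\Gamma_{(r)}(u_r^a,z_r^\alpha)&=r^{-1}\Gamma(u^a,z^\alpha)+O(r), & \Delta_{(r)}z_r&=Lz+\ve r^2\Delta_\V z,\\
\Gamma_{(r)}(z_r^\alpha,z_r^\beta)&=r^{-2}\Gamma(z^\alpha,z^\beta)+\ve\Gamma^\V(z^\alpha,z^\beta).
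\end{align*}
By Lemma \ref{taylor} and the regularity of $x$, on each rescaled ball $\Phi_r$ is bounded in $W^{1,2}$ and its Laplacian is bounded in $L^2$. By (R3), a subsequence converges to a map $\Phi=(\bar u,\bar z)$ on $Y$. This subsequence works for all $\ve$, since $L^2_{loc}$ convergence does not depend on $\ve$. The Gram matrices converge in measure, and for every $\ve$ the Laplacian of $d^Y_\ve$ satisfies
\begin{equation}\label{laplace}
\Delta_\ve\bar u=0,\qquad \Delta_\ve\bar z=Lz(x).
\end{equation}

We next identify the limit of the Gram matrices. We know that $\Gamma(u^a,u^b)\to\delta_{ab}$ and $\Gamma^\V(z^\alpha,z^\beta)\to\delta_{\alpha\beta}$ in measure. By Lemma \ref{taylor}, $r^{-1}\Gamma(u^a,z^\alpha)\to(A^\alpha\bar u)_a$. On a set of density one at $x$, the matrix $G$ has rank $k$ and the block $\Gamma(u,u)$ is invertible. There the Schur complement vanishes, that is,
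\[
\Gamma(z,z)=\Gamma(z,u)\,\Gamma(u,u)^{-1}\,\Gamma(u,z).
\]
Hence $r^{-2}\Gamma(z^\alpha,z^\beta)\to\langle A^\alpha\bar u,A^\beta\bar u\rangle$ in measure. Altogether, on $(Y,d^Y_\ve)$,
\[
\Gamma^\ve(\bar u^a,\bar u^b)=\delta_{ab},\quad \Gamma^\ve(\bar u^a,\bar z^\alpha)=(A^\alpha\bar u)_a,\quad \Gamma^\ve(\bar z^\alpha,\bar z^\beta)=\langle A^\alpha\bar u,A^\beta\bar u\rangle+\ve\delta_{\alpha\beta}.
\]
These are the coefficients of the inverse of $\mathbf g_\ve$ at $\Phi$. By (R1), $\bar u$ is Lipschitz, and then $\bar z$ is locally Lipschitz. Lemma \ref{recognition} shows that $\Phi$ is an isometry from $(Y,d^Y_\ve)$ onto $(\G_x,\mathbf g_\ve)$, for every $\ve$. The bounds $|u|\le Cd(x,\cdot)$ and $[\,|z|^2]_{x,r}\le Cr^4$ pass to the limit and give $\Phi(y_0)=0$.

Suppose that the brackets $[X_a,X_b]$ do not span $\R^l$. Then $S=\sum\lambda_\alpha A^\alpha$ is symmetric for some unit vector $\lambda$. The nonconstant function $\zeta=\lambda\cdot z-\frac12\langle Su,u\rangle$ on $\G_x$ is annihilated by all the $X_a$, so it is $\sqrt\ve$-Lipschitz for $\mathbf g_\ve$. Thus $\zeta\circ\Phi$ is $\sqrt\ve$-Lipschitz for $d^Y$ for every $\ve$, which is absurd. So $\G_x$ is a Carnot group with layers of dimensions $k$ and $l$. The distances of $\mathbf g_\ve$ converge to $d_{CC}$ as $\ve\to0$, and consequently $\Phi$ is an isometry from $d^Y$ to $d_{CC}$.

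It remains to find $\nu=\Phi_*\mu^Y$. Put $c_\alpha=Lz^\alpha(x)-\mathrm{tr}\,A^\alpha$. By \eqref{laplace} and the chain rule, $\Delta_\ve$ acts on $C_0^\infty(\G_x)$ as the elliptic operator
\[
\sum_aX_a^2+\ve\sum_\alpha Z_\alpha^2+\sum_\alpha c_\alpha Z_\alpha .
\]
Since $\int\Delta_\ve\phi\,d\nu=0$ for all test functions $\phi$, the measure $\nu$ has a smooth density $w$. The identity $\int\psi\Delta_\ve\phi\,d\nu=-\int\Gamma^\ve(\phi,\psi)\,d\nu$ then reads
\[
\sum_a(X_aw)X_a+\ve\sum_\alpha(Z_\alpha w)Z_\alpha=w\sum_\alpha c_\alpha Z_\alpha .
\]
As this holds for all $\ve$, we get $X_aw=Z_\alpha w=0$. So $w$ is constant.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{tangent}.} Almost every $x$ is regular for some $f$. The group $\G_x$ is defined by the matrices of Lemma \ref{taylor}, which do not depend on any sequence of radii. By Proposition \ref{blowup}, every sequence of rescalings has a subsequence converging to $\G_x$ with the Haar measure that gives mass one to the unit ball. Hence the whole family converges. \hfill$\Box$

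\section{Rectifiability}

The groups $\G_x$ may vary with $x$, as they do on a smooth manifold. The natural models are therefore sub-Riemannian manifolds rather than a fixed group.

\begin{theorem}\label{rect}
Let $(X,d,\mu)$ be a limit space and $N$ the integer of Theorem \ref{tangent}. Up to a $\mu$-null set, $X$ is the union of countably many compact sets $E_i$ with the following properties.
\begin{enumerate}
\item There are an open set $\Omega_i\subset\R^N$ and a $C^1$ distribution $\D_i$ on it, of rank $k_i$ and with $\D_i+[\D_i,\D_i]=T\Omega_i$, such that $(E_i,d)$ is bi-Lipschitz to a subset of $\Omega_i$ with the Carnot-Carath\'eodory distance of $\D_i$.
\item On $E_i$ we have $k(x)=k_i$, and $\mu$ is equivalent to the Hausdorff measure of $d$ of dimension $Q_i=k_i+2(N-k_i)$.
\end{enumerate}
\end{theorem}

Fix $f\in\A_0^N$ and let $E$ be the set of points which are regular for $f$. We are free to replace $E$ by each of countably many compact subsets which cover it up to a null set. We first use this freedom to arrange three properties.

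\medskip

(a) \emph{The map $f$ is bi-Lipschitz from $(E,d_1)$ to $\R^N$, and $f_*(\mu|_E)$ is equivalent to Lebesgue measure on $f(E)$.} Indeed, let $\varphi$ be a chart as in (R2). A Lipschitz extension of $f\circ\varphi^{-1}$ is differentiable at $\varphi(x)$ for almost every $x$ in its domain. If its differential is singular and $x$ is a density point of the domain for $d_1$, then some nontrivial combination $\lambda\cdot f$ has zero slope at $x$. By (R1) and the invertibility of $G+V$, this happens only on a null set. A Lipschitz map is bi-Lipschitz on countably many pieces of the set where its differential is invertible \cite[3.2.2]{Federer}. Finally we discard the set where the density of $f_*(\mu|_E)$ vanishes.

(b) \emph{The matrix $G$ is $d_1$-Lipschitz on $E$, and $[\Theta]_{y,s}$ is bounded for $y\in E$ and $s\le1$.} This follows from the Lusin-Lipschitz property of Sobolev functions on a doubling space with a Poincar\'e inequality, and from the maximal theorem.

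(c) \emph{On $E$ the matrix $G$ has constant rank $k$, and after permuting the $f^a$ its upper left $k\times k$ block is invertible.}

\medskip

Write $p=(p',p'')\in\R^k\times\R^l$. For $y\in E$, the range of $G(y)$ is the graph of a linear map $\R^k\to\R^l$, which by (a)--(c) is a Lipschitz function of $f(y)$. A Lipschitz function coincides with a $C^1$ function outside a set of arbitrarily small Lebesgue measure. So we may assume that this linear map is $\beta(f(y))$, with $\beta$ of class $C^1$ on $\R^N$. Let $\D_p$ be the graph of $\beta(p)$, and put
\[
\varrho(p,q)=|q'-p'|+|q''-p''-\beta(p)(q'-p')|^{1/2}.
\]
For $x\in E$, we can and do choose the functions $u$ and $z$ of \eqref{normalform} as invertible linear images of
\[
f'-f'(x)\qquad\text{and}\qquad f''-f''(x)-\beta(f(x))(f'-f'(x)).
\]
Then $\varrho(f(x),f(y))$ is comparable to $|u(y)|+|z(y)|^{1/2}$.

\begin{lemma}\label{box}
For $x\in E$, the ratio $\varrho(f(x),f(y))/d(x,y)$ stays between two positive constants as $y\to x$ in $E$.
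\end{lemma}

\begin{proof}
Let $y_i\in E$ and $r_i=d(x,y_i)\to0$, $r_i>0$. Extract a subsequence as in Proposition \ref{blowup}, along which $y_i$ converges to a point $\bar y$ with $d^Y(y_0,\bar y)=1$. Since $\Phi(\bar y)\ne0$, it suffices to show that $\Phi_{r_i}(y_i)\to\Phi(\bar y)$. For the component $u$, this holds because the $u_r$ are uniformly Lipschitz for $d/r$.

Let $w=\Gamma(z^\alpha)^{1/2}$. By (b) and Lemma \ref{telescope}, $[\,|w-w(y_i)|^2]_{y_i,s}\le Cs^2$ for small $s$, uniformly in $i$. By Lemma \ref{taylor} and doubling, $[w^2]_{y_i,r_i}\le Cr_i^2$. Hence $w(y_i)\le Cr_i$, and therefore $[\Gamma^{s^2}(z^\alpha)]_{y_i,s}\le C(r_i^2+s^2)$. We apply Lemma \ref{telescope} to $z^\alpha$ with $s=\delta r_i$, $\delta\le1$, and obtain
\[
\big[\,|z_{r_i}-z_{r_i}(y_i)|^2\big]_{y_i,\delta r_i}\le C\delta^2 .
\]
Now $z_{r_i}\to\bar z$ in $L^2_{loc}$ and $\bar z$ is continuous. Letting $i\to\infty$ and then $\delta\to0$, we get $z_{r_i}(y_i)\to\bar z(\bar y)$.
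\end{proof}

\begin{lemma}\label{bracket}
If $x\in E$ is a density point of $E$ for $d$, then $\D+[\D,\D]=\R^N$ at $f(x)$.
\end{lemma}

\begin{proof}
In the affine coordinates $(u,z)$ of $\R^N$, the distribution $\D$ is the graph of a $C^1$ matrix $\hat\beta$ which vanishes at the origin. On $E$ we have $\hat\beta(u,z)=\Gamma(z,u)\Gamma(u,u)^{-1}$. We divide by $r$ and blow up. The entry $(\alpha,a)$ of the right hand side converges in measure to $(A^\alpha\bar u)_a$. Since $z/r\to0$, the same entry of the left hand side converges to $\sum_b\partial_{u^b}\hat\beta^\alpha_a(0)\bar u^b$. Thus $\partial_{u^b}\hat\beta^\alpha_a(0)=A^\alpha_{ab}$. So the fields $\partial_{u^a}+\sum_\alpha\hat\beta_a^\alpha\partial_{z^\alpha}$ have at the origin the same brackets as the fields $X_a$ of $\G_x$. We conclude by Proposition \ref{blowup}.
\end{proof}

The last lemma is the ball-box theorem for $C^1$ distributions of step two (compare \cite{BBP}). We recall the short argument.

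\begin{lemma}\label{ballbox}
Near a point where $\D+[\D,\D]=\R^N$, the Carnot-Carath\'eodory distance $d_\D$ is comparable to $\varrho$.
\end{lemma}

\begin{proof}
A horizontal curve of length $r$ from $p$ stays within $Cr^2$ of the plane $p+\D_p$. Hence $\varrho\le Cd_\D$. Conversely, the horizontal lift from $p$ of the segment $[p',q']$ ends at a point $(q',q''-\zeta)$ with $|\zeta|\le C\varrho(p,q)^2$. Let $Y_a=\partial_a+\sum_\alpha\beta_a^\alpha\partial_\alpha$. By Taylor's formula, the horizontal lift of a loop of length $r$ in $\R^k$ produces the displacement
\[
\sum_{a<b}S_{ab}[Y_a,Y_b]+o(r^2),
\]
locally uniformly. Here the $S_{ab}$ are the signed areas of the loop and the brackets are evaluated at the starting point. Since the brackets span $\R^l$, a loop of length $C|\zeta|^{1/2}$ reduces a small discrepancy $\zeta$ by at least one half. Iterating, we reach $q$ with total length at most $C\varrho(p,q)$.
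\end{proof}

\noindent\textbf{Proof of Theorem \ref{rect}.} By Lemma \ref{box}, $E$ is the union over $q\in\mathbb N$ of the closed sets of points $x$ such that
\[
q^{-1}d(x,y)\le\varrho(f(x),f(y))\le q\,d(x,y)\quad\text{for all }y\in E\cap B(x,1/q).
\]
We cut these sets into compact pieces of small diameter, and use Lemma \ref{bracket} to discard a null set. By Lemma \ref{ballbox}, $f$ is then bi-Lipschitz from $d$ to $d_\D$ on each piece. The same lemma shows that small balls of $d_\D$ of radius $r$ have Lebesgue measure comparable to $r^{k+2l}$. So the Hausdorff measure of $d_\D$ of dimension $k+2l$ is locally comparable to Lebesgue measure, and (a) gives the second assertion. Countably many maps $f$ cover almost all of $X$. \hfill$\Box$

\section{Spectral convergence and non-collapsed limits}

The Cheeger energy $\Ch$ of $(X,d,\mu)$ is the lower semicontinuous envelope in $L^2$ of $\int(\lip\,h)^2d\mu$, defined on $d$-Lipschitz functions with compact support \cite{Cheeger}. By \cite{AGS}, the slope may be replaced here by the asymptotic Lipschitz constant $\lip_ah(x)=\lim_{r\to0}\mathrm{Lip}(h|_{B(x,r)})$. Let $\E_j(h)=\int\Gamma(h)\,d\mu_j$ be the Dirichlet form of the horizontal Laplacian of $\M_j$.

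\begin{theorem}\label{spectral}
The energy $\Ch$ is a quadratic form, and $\E_j\to\Ch$ in the sense of Mosco. If $X$ is compact, then the generator of $\Ch$ has discrete spectrum, and for every $i$ the $i$-th eigenvalue of $-L$ on $\M_j$ converges to the $i$-th min-max value of $\Ch$.
\end{theorem}

\begin{proof}
Let $\E$ be the lower semicontinuous envelope in $L^2$ of the quadratic form $\int\Gamma(h)\,d\mu$ on $W^{1,2}$. It is again a quadratic form. We first show that $\E=\Ch$.

If $h$ is $d_1$-Lipschitz, its slope for $d$ is at most its slope for $d_\ve$, which equals $\Gamma^\ve(h)^{1/2}$ almost everywhere. Letting $\ve\to0$ and using density, we get $\Ch\le\E$.

Conversely, let $h$ be $d$-Lipschitz with compact support. Cover its support by finitely many small open sets $U_i$. Take $d_1$-Lipschitz functions $\chi_i\ge0$ supported in $U_i$, whose sum is at most $1$ and equals $1$ near the support of $h$. Let $\Lambda_i$ be the Lipschitz constant of $h$ on $U_i$, and set
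\[
h_{i,\ve}=\inf_{y\in U_i}\big(h(y)+\Lambda_id_\ve(\cdot,y)\big),\qquad h_\ve=\sum_i\chi_ih_{i,\ve}.
\]
Then $\Gamma(h_{i,\ve})\le\Lambda_i^2$, and $h_{i,\ve}\to h$ uniformly on $U_i$ by \eqref{dist}. Since $h\sum_id\chi_i=0$, the Leibniz rule gives $\Gamma(h_\ve)^{1/2}\le\sum\chi_i\Lambda_i+o(1)$ uniformly as $\ve\to0$. Hence $\E(h)\le\int(\sum\chi_i\Lambda_i)^2d\mu$. Refining the cover yields $\E(h)\le\int(\lip_ah)^2d\mu$, and so $\E\le\Ch$.

We turn to Mosco convergence. For $f\in\A$, the functions $f_j$ of Proposition \ref{calculus} converge strongly in $L^2$, and
\[
\E_j(f_j)=-\int f_jLf_j\,d\mu_j\longrightarrow-\int fLf\,d\mu=\int\Gamma(f)\,d\mu .
\]
A diagonal argument gives recovery sequences for $\E$. Now let $h_j\to h$ weakly in $L^2$, and put $h_j^t=e^{t\Delta_1}h_j$. Since $e^{t\Delta_1}$ is a contraction commuting with $L$, we have $\E_j(h_j^t)\le\E_j(h_j)$. The spectral theorem also gives $\int\Gamma^\V(h_j^t)\,d\mu_j\le\|h_j\|_2^2/t$. By (R4),
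\[
\E(e^{t\Delta_1}h)\le\int\Gamma^\ve(e^{t\Delta_1}h)\,d\mu\le\liminf_j\E_j(h_j)+\frac{\ve}{t}\sup_j\|h_j\|_2^2 .
\]
Letting $\ve\to0$ and then $t\to0$, we obtain $\E(h)\le\liminf\E_j(h_j)$. The limit $\Ch$ does not depend on the subsequence chosen in Section 3, so the whole sequence converges.

Suppose finally that $X$ is compact, so that $\M_j$ is compact for large $j$. If $Lh=-\lambda h$ on $\M_j$ and $\|h\|_2=1$, integrating \eqref{CD} gives
\[
(\rho_2-\ve\lambda)\int\Gamma^\V(h)\,d\mu_j\le\lambda^2+\Big(K+\frac\kappa\ve\Big)\lambda .
\]
With $\ve=\rho_2/(2+2\lambda)$, we see that eigenfunctions with bounded eigenvalues are bounded in the Riemannian space $W^{1,2}$. By (R3) they converge strongly in $L^2$ along subsequences. The min-max principle and the lower semicontinuity just proved show that the lower limit of the $i$-th eigenvalues is at least the $i$-th min-max value of $\Ch$. Recovery sequences give the opposite inequality for the upper limit. If the min-max values were bounded, we would obtain an infinite orthonormal family which is bounded in $W^{1,2}(X)$, contradicting (R3). So the spectrum is discrete.
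\end{proof}

We end with the case where volumes stay bounded from below. Put $Q=n+2m$.

\begin{theorem}\label{noncollapsed}
Suppose that $\inf_j\vol(B(o_j,1))>0$. Then:
\begin{enumerate}
\item For almost every $x$, the layers of $\G_x$ have dimensions $n$ and $m$.
\item For $r\le1$, the measure $\mu(B(x,r))$ is comparable to $r^Q$, uniformly for $x$ in bounded sets. In particular $(X,d)$ has Hausdorff dimension $Q$.
\item Outside a closed set of Hausdorff dimension at most $Q-2$ for $d$, the space $X$ is a topological manifold of dimension $n+m$.
\end{enumerate}
If instead $\vol(B(o_j,1))\to0$, then $N\le n+m-1$, and $Q_i\le Q-1$ in Theorem \ref{rect}.
\end{theorem}

\begin{proof}
By \eqref{BBGM} and the Bishop-Gromov inequality, the sequence collapses for $d$ exactly when it collapses for $d_1$. By \cite{CC1}, $N\le n+m-1$ if it collapses and $N=n+m$ otherwise. Since $k\le n$ and $l\le m$, this proves the first assertion and the last one.

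We prove the second assertion on $\M_j$. By \eqref{ricci} and Bishop's inequality,
\[
\vol(B(x,r))\le r^m\vol_{g_{r^2}}(B_{r^2}(x,r))\le Cr^Q .
\]
For the lower bound, let $S^\rho$ be the set of points at leafwise distance less than $\rho$ from $S=B(x,r)$. By Lemma \ref{estimates}, $B_1(x,r)\subset S^r$ and $S^{r^2}\subset B(x,Cr)$. Let $\nu$ be the volume of the leaves and $B_F$ their balls. Locally $\vol$ is the product of $\nu$ and a holonomy invariant transverse measure. Hence the measure $d\nu(y')\,d\vol(y)$ on pairs of points of a same leaf is symmetric in $y$ and $y'$. Against this measure we integrate
\[
\frac{\mathbf 1_{S^r}(y)\,\mathbf 1_{S^{r^2}}(y')\,\mathbf 1_{B_F(y,2r)}(y')}{\nu(B_F(y,2r))},
\]
and we use the Bishop-Gromov inequality in the leaves, which have nonnegative curvature. For $y\in S^r$, the set $S^{r^2}\cap B_F(y,2r)$ contains a leafwise ball of radius $r^2$ centered within $r$ of $y$. Integrating first in $y'$, we get at least $(r/3)^m\vol(S^r)$. Integrating first in $y$, we get at most $2^m\vol(S^{r^2})$. Therefore
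\[
\vol(B(x,Cr))\ge(r/6)^m\vol(B_1(x,r)).
\]
The right hand side is at least a constant times $r^{n+2m}$, uniformly for $x$ at bounded distance from $o_j$. Both bounds pass to the limit.

By \cite{CC1}, $X$ is a topological manifold outside a closed set whose Hausdorff dimension for $d_1$ is at most $n+m-2$. A ball of radius $r$ for $d_1$ has measure $O(r^{n+m})$. By the second assertion, it is covered by $O(r^{-m})$ balls of radius $r$ for $d$. So the Hausdorff dimension of this set for $d$ is at most $n+m-2+m=Q-2$.
\end{proof}

In a collapsed limit the topological dimension $N$ of the tangent groups is constant, but we do not know whether the rank $k(x)$ is almost everywhere constant as well.

\end{document}
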